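\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}
\title{The Cohomological Equation for Non-Commutative Cocycles over Ergodic Toral Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be an ergodic toral automorphism, not necessarily hyperbolic, and let $A$ be a H\"older cocycle with values in a Lie group, in the units of a Banach algebra, or in a group of diffeomorphisms. We prove that $A$ is a coboundary if and only if its periodic data are trivial. The same holds for nilmanifold automorphisms with no root of unity as an eigenvalue. On tori we also prove that a matrix cocycle with bounded periodic data preserves a H\"older metric.
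\end{abstract}

\section{Introduction}

Let $f:M\to M$ be a diffeomorphism of a closed manifold and $G$ a topological group. A \emph{cocycle} is a continuous map $A:M\to G$, and we put $A^n(x)=A(f^{n-1}x)\cdots A(x)$. It is a \emph{coboundary} if the cohomological equation
\begin{equation}\label{eq:cob}
A(x)=u(fx)\,u(x)^{-1}
\end{equation}
has a continuous solution $u:M\to G$. The products $A^n(p)$ with $f^np=p$ are the \emph{periodic data} of $A$. For a coboundary they are all trivial, and the Liv\v sic problem asks for the converse. We solve it for non-commutative groups over a class of partially hyperbolic systems.

Let $M=N/\Gamma$ be a compact nilmanifold with base point $o=\Gamma$. We call an automorphism $f$ of $M$ \emph{quasi-hyperbolic} if no eigenvalue of $D_of$ is a root of unity. Eigenvalues of modulus one and Jordan blocks are allowed. On a torus, these are exactly the ergodic automorphisms.

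We consider three types of groups. Each has a complete metric $d_G$, to which H\"older continuity refers, and a \emph{distortion} $\ell:G\to[1,\infty]$.
\begin{itemize}
\item[(L)] $G$ is a Lie group, $d_G$ is a right-invariant Riemannian distance truncated at $1$, and $\ell(g)=\max\|\mathrm{Ad}\,g^{\pm1}\|$.
\item[(B)] $G$ is a closed subgroup of the units of a Banach algebra, $d_G(g,h)=\|g-h\|+\|g^{-1}-h^{-1}\|$, and $\ell(g)=\max\|g^{\pm1}\|$.
\item[(D)] $G$ is the homeomorphism group of a closed connected Riemannian manifold $X$, $d_G(g,h)=d_{C^0}(g,h)+d_{C^0}(g^{-1},h^{-1})$, and $\ell(g)=\max\mathrm{Lip}(g^{\pm1})$. Here we always require that $A$ take values in $\Diff^r(X)$ for some $r\in\{2,3,\dots,\infty\}$, with $A(x)^{\pm1}$ uniformly bounded in $C^j$ for every finite $j\le r$.
\end{itemize}
The \emph{distortion exponent} of a cocycle is
$$\kappa(A)=\lim_{n\to\infty}\frac1n\log\sup_x\ell(A^n(x)).$$

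Over hyperbolic systems, Liv\v sic \cite{L1,L2} settled the abelian case. The non-commutative case stayed open until Kalinin \cite{K} solved it for matrices and Lie groups. Grabarnik and Guysinsky \cite{GG} treated Banach rings. Diffeomorphism groups were treated by Kocsard and Potrie \cite{KP} in low dimension and by Avila, Kocsard and Liu \cite{AKL} in general.

\begin{theorem}[\cite{L1,L2,K,GG,AKL}]\label{thm:anosov}
Let $f$ be a transitive Anosov diffeomorphism. A H\"older map into a connected Lie group, the units of a Banach algebra, or $\Diff^r(X)$ with $r>1$, is a coboundary as soon as its periodic data are trivial.
\end{theorem}

For automorphisms that are not hyperbolic, the basic result is due to Veech. Its proof uses Fourier series.

\begin{theorem}[\cite{V}]\label{thm:veech}
Let $f$ be an ergodic toral automorphism. A real $C^\infty$ function whose sum over every periodic orbit vanishes is a coboundary with a $C^\infty$ solution. The statement is false in general with $C^1$ in place of $C^\infty$.
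\end{theorem}

Extending Theorem \ref{thm:anosov} to partially hyperbolic systems is a natural problem; see for instance the introduction of \cite{ZC}. The results of \cite{KK,W,KS2} assume accessibility and use periodic cycle functionals in place of periodic orbits. Those of \cite{BP,ZC} need a hyperbolic measure. Neither hypothesis holds for a non-hyperbolic toral automorphism. Moreover, the Anosov closing lemma fails, since an error in the center direction does not decay along the orbit, and in the irreducible case there are no nontrivial homoclinic points \cite{Lind}. We know of no earlier periodic orbit theorem for general non-commutative cocycles over these maps.

Our main result is the following. By transitivity, continuous solutions of \eqref{eq:cob} differ by a constant right factor, so we normalize them by $u(o)=1$.

\begin{theorem}\label{thm:main}
Let $f$ be a quasi-hyperbolic nilmanifold automorphism, for example an ergodic toral automorphism. Let $A$ be a $\theta$-H\"older cocycle of type {\rm(L)}, {\rm(B)} or {\rm(D)}, where $0<\theta\le1$.
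\begin{enumerate}[{\bf I.}]
\item {\bf Solvability.} The cocycle $A$ is a coboundary if and only if its periodic data are trivial.
\item {\bf H\"older regularity.} The solution $u$ is $\beta$-H\"older for every $\beta<\theta$. In type {\rm(D)} it is also a H\"older map into $\Diff^s(X)$ for every $1\le s<r$.
\item {\bf Smoothness.} In type {\rm(L)}, if $A$ is $C^k$ with $k\in\{1,2,\dots,\infty\}$, then $u$ is $C^s$ for every $s<k$. In type {\rm(D)}, if $(x,z)\mapsto A(x)z$ is $C^\infty$, then so is $(x,z)\mapsto u(x)z$.
\end{enumerate}
\end{theorem}

No smallness or bunching is assumed. By Theorem \ref{thm:veech}, one cannot take $s=k$ in the third item.

\begin{corollary}
A $C^\infty$ skew product $F(x,z)=(fx,A(x)z)$ on $\T^d\times X$ over an ergodic automorphism is conjugate to $f\times\mathrm{id}$ by a $C^\infty$ diffeomorphism preserving each fiber, if and only if $F^n$ is the identity on the fiber of every point $p=f^np$.
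\end{corollary}

We deduce the first item of Theorem \ref{thm:main} from a result about two cocycles. Over hyperbolic systems, results of this kind are due to Parry, Schmidt, Sadovskaya and Backes \cite{P2,Sch,S1,B}; see \cite{KS3,S2} for recent work on periodic data.

\begin{theorem}\label{thm:two}
For every quasi-hyperbolic $f$ there is $K>0$ with the following property. Let $A,B:M\to G$ be $\theta$-H\"older cocycles of type {\rm(L)}, {\rm(B)} or {\rm(D)} with the same periodic data, and suppose that $K\kappa(B)<\theta$. Then
$$A(x)=u(fx)B(x)u(x)^{-1}$$
for a map $u:M\to G$ with $u(o)=1$ which is $\beta$-H\"older for every $\beta<\theta-K\kappa(B)$.
\end{theorem}

The next theorem extends the second main result of \cite{K}, and its refinement in \cite{KS1}, to all ergodic toral automorphisms.

\begin{theorem}\label{thm:bdd}
Let $f$ be an ergodic automorphism of $\T^d$ and let $A:\T^d\to GL(m,\R)$ be H\"older. If the periodic data lie in a compact subset of $GL(m,\R)$, then $A$ preserves a H\"older field of inner products. In particular, all the products $A^n(x)$ lie in one compact set.
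\end{theorem}

\begin{remark}
The condition on $B$ in Theorem \ref{thm:two} is stronger than the usual fiber bunching, and we do not optimize $K$. On nilmanifolds other than tori, ergodic automorphisms may have a root of unity as an eigenvalue, as in the Heisenberg case. We make no claim about those.
\end{remark}

The method comes from Li and Shi \cite{LS}, who study real cocycles with trivial periodic cycle functional on $3$-manifolds. They solve the equation on the $su$-leaf of a fixed point. The obstruction to extending this solution is a cocycle over the action of the deck group on the fixed center leaf, an action also used by Rodriguez Hertz \cite{RH}. The action is Diophantine, while the cocycle grows only logarithmically.

We exploit the same contrast between polynomial recurrence and slow growth. The invariant leaves return within distance $\delta$ after $O(\log\frac1\delta)$ iterates. On so short a time scale a closing lemma does hold, with a logarithmic loss. A sum over dyadic scales then replaces the Fourier series of \cite{LS}, and this does not need commutativity.

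\medskip
\noindent{\bf Organization of the paper:} Section \ref{s:pre} contains the closing lemma and the growth estimate. Theorems \ref{thm:two}, \ref{thm:main} and \ref{thm:bdd} are proved in Sections \ref{s:two}, \ref{s:main} and \ref{s:bdd} respectively.

\section{Preliminaries and growth of cocycles}\label{s:pre}

Let $f$ be quasi-hyperbolic and let $L$ be the induced automorphism of the Lie algebra $\fn$ of $N$, so that $f(\exp(v)x)=\exp(Lv)f(x)$. A right-invariant metric on $N$ descends to $M$, and $\dist(\exp(v)x,x)\le|v|$. Write $\fn=\fn^s\oplus\fn^c\oplus\fn^u$ for the stable, center and unstable splitting. Fix $\lambda>0$ with
$$\|L^n|_{\fn^s}\|+\|L^{-n}|_{\fn^u}\|\le Ce^{-\lambda n}\qquad(n\ge0).$$
On $\fn^c$ the powers of $L^{\pm1}$ grow at most polynomially. The spaces $\fn^s$, $\fn^u$, $\fn^{sc}=\fn^s\oplus\fn^c$ and $\fn^{cu}=\fn^c\oplus\fn^u$ are subalgebras. For $*=s,u$ put
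$$W^*(R)=\{\exp(v)o:\ v\in\fn^*,\ |v|\le R\},\qquad W^*=\bigcup_RW^*(R).$$
The letters $C$ and $c$ denote positive constants that may change from line to line.

The map $f$ is ergodic for Haar measure by Parry's criterion \cite{P1}, so the following applies.

\begin{lemma}[\cite{GS}]\label{lem:mix}
For every $\beta\in(0,1]$ there are $C,c>0$ such that for all $\beta$-H\"older functions $\varphi,\psi$ and all $n\ge0$,
$$\Big|\int\varphi\cdot(\psi\circ f^n)-\int\varphi\int\psi\Big|\le Ce^{-cn}\|\varphi\|_{C^\beta}\|\psi\|_{C^\beta}.$$
\end{lemma}

We record the Diophantine property of the invariant leaves.

\begin{lemma}\label{lem:dio}
There is $\tau\ge1$ such that the following hold for all small $\delta>0$.
\begin{enumerate}
\item If $x,y\in M$ and $n\ge\tau\log\frac1\delta$, then some $z$ satisfies $\dist(z,x)\le\delta$ and $\dist(f^nz,y)\le\delta$.
\item The sets $W^u(\delta^{-\tau})$ and $W^s(\delta^{-\tau})$ are $\delta$-dense in $M$.
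\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, apply Lemma \ref{lem:mix} to bump functions on the two $\delta$-balls. For the second, use the first with $x=o$, with $\delta^2$ in place of $\delta$, and with $n=\lceil2\tau\log\frac1\delta\rceil$. Write $z=\exp(w)\exp(v)o$ with $w\in\fn^{sc}$, $v\in\fn^u$ and $|v|,|w|\le C\delta^2$. Then $\exp(L^nv)o$ is within $\delta^2+|L^nw|\le\delta$ of $y$, and $|L^nv|\le\|L\|^n$. Enlarging $\tau$ gives the statement for $W^u$. For $W^s$ use $f^{-1}$.
\end{proof}

The next two lemmas are quantitative forms of the weak specification property of Marcus and Lind \cite{M,Lind}.

\begin{lemma}\label{lem:close}
There are $a,C>0$ and a set $\mathcal N$ of positive integers with bounded gaps for which the following holds. Let $n\in\mathcal N$, and let $(x_j)_{j\in\Z/n}$ satisfy $\dist(fx_j,x_{j+1})\le\delta$, where $Cn^a\delta\le1$. Then there is $p=f^np$ with $\dist(f^jp,x_j)\le Cn^a\delta$ for all $j$.
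\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_l$ be the eigenvalues of modulus one. The closure of the sequence $(\zeta_1^n,\dots,\zeta_l^n)$ is a compact group that projects onto each circle factor. Hence almost every element of it has no coordinate equal to $1$. A minimal rotation visits every nonempty open set with bounded gaps. So for some $c>0$ the set
$$\mathcal N=\{n\ge1:\ |\zeta_i^n-1|\ge c\text{ for all }i\}$$
has bounded gaps.

For $n\in\mathcal N$ consider the operator $(\mathcal Lv)_j=v_{j+1}-Lv_j$ on $\fn^{\Z/n}$ with the maximum norm. On $\fn^s$ and $\fn^u$ it is inverted by geometric series. On $\fn^c$ the equation $\mathcal Lv=e$ is solved by
$$v_0=(I-L^n)^{-1}\sum_{j=0}^{n-1}L^{n-1-j}e_j$$
and forward iteration. The determinant of $I-L^n$ on $\fn^c$ is bounded away from zero, so Cramer's rule gives $\|\mathcal L^{-1}\|\le Cn^a$.

Write $fx_j=\exp(e_j)x_{j+1}$ with $|e_j|\le C\delta$. The points $\exp(v_j)x_j$ form an orbit if $(\mathcal Lv)_j=Q_j(v_j)$, where
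$$Q_j(v)=\log\big(\exp(Lv)\exp(e_j)\big)-Lv .$$
On the unit ball $Q_j$ has $C^1$ norm at most $C\delta$. So $\mathcal L^{-1}Q$ is a contraction of the unit ball, and its fixed point has norm at most $Cn^a\delta$.
\end{proof}

\begin{lemma}\label{lem:shadow}
Let $0<\eta<1$. For all large $n$ and all $x\in M$ there is $p=f^{n'}p$ with $n\le n'\le n+3\tau\eta n$ and $\dist(f^jp,f^jx)\le e^{-\eta n}$ for $0\le j<n$.
\end{lemma}

\begin{proof}
Put $\delta=e^{-2\eta n}$ and choose $n'\in\mathcal N$ with $2\tau\eta n\le n'-n\le3\tau\eta n$. By Lemma \ref{lem:dio} there is an orbit segment of length $n'-n$ from the $\delta$-ball about $f^nx$ to the $\delta$-ball about $x$. Append it to $x,\dots,f^{n-1}x$ and apply Lemma \ref{lem:close}.
\end{proof}

A sequence is \emph{subexponential} if it is at most $C_\eps e^{\eps n}$ for every $\eps>0$. We use two standard facts.

\begin{lemma}\label{lem:jets}
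Let $r\ge1$ be an integer.
\begin{enumerate}
\item Consider composable germs of $C^r$ maps with uniformly bounded derivatives up to order $r$. If the first derivatives of the compositions of $n$ consecutive germs are uniformly subexponential, then so are their derivatives up to order $r$.
\item If functions on a ball or a closed manifold converge exponentially fast in $C^0$ and have subexponential $C^r$ norms, then they converge in $C^s$ for every $s<r$. The bound on the limit depends only on the constants involved.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull-back of $r$-jets of functions is block triangular with bounded entries, and its diagonal blocks are symmetric powers of the first derivative. A block of an $n$-fold product is a sum of $O(n^r)$ terms, each containing at most $r$ off-diagonal factors. This gives the first item. For the second, apply $\|g\|_{C^s}\le C\|g\|_{C^0}^{1-s/r}\|g\|_{C^r}^{s/r}$ to consecutive differences.
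\end{proof}

In all three types of groups, $\ell$ is symmetric and submultiplicative, and $d_G(ghg',gh'g')\le\ell(g)\ell(g')d_G(h,h')$. Changing one factor at a time gives
\begin{equation}\label{eq:tel}
d_G(g_n\cdots g_1,h_n\cdots h_1)\le\sum_{j=1}^n\ell(g_n\cdots g_{j+1})\,\ell(h_{j-1}\cdots h_1)\,d_G(g_j,h_j).
\end{equation}

As in \cite{K}, the first task is to bound the growth of a cocycle by its periodic data. In type (D) we borrow from \cite{AKL} the idea of shadowing a regular orbit in the fiber.

\begin{proposition}\label{prop:growth}
Let $A$ be a $\theta$-H\"older cocycle of type {\rm(L)}, {\rm(B)} or {\rm(D)}. If $\ell(A^n(p))\le Ce^{\kappa_0n}$ whenever $f^np=p$, then $\kappa(A)\le\kappa_0$.
\end{proposition}

\begin{proof}
Fix $0<\eta<1$. For large $n$ and any $x$, take $p$ and $n'$ from Lemma \ref{lem:shadow}. Since $A^{n'}(p)=A^{n'-n}(f^np)A^n(p)$, we have
\begin{equation}\label{eq:up}
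\ell(A^n(p))\le e^{(\kappa_0+C_1\eta)n},
\end{equation}
with $C_1$ independent of $\eta$. We choose $x$ to make the left side large. Fix $0<\eps<\theta\eta/20$.

\emph{Type} (B). Put $\kappa=\kappa(A)$. By subadditivity, some $x$ has $\ell(A^n(x))\ge e^{\kappa n}$. By \eqref{eq:tel},
$$|\ell(A^n(p))-\ell(A^n(x))|\le d_G(A^n(p),A^n(x))\le C_\eps n\,e^{(\kappa+\eps-\theta\eta)n}=o(e^{\kappa n}).$$
So \eqref{eq:up} gives $\kappa\le\kappa_0+C_1\eta$. Let $\eta\to0$.

\emph{Type} (L). Apply the previous case to $\mathrm{Ad}\circ A$.

\emph{Type} (D). By interpolation, $A$ is $\frac\theta2$-H\"older for the $C^1$ distance. Let $F(x,z)=(fx,A(x)z)$. The growth rate of $\sup_x\mathrm{Lip}\,A^n(x)$ is the supremum, over ergodic measures of $F$, of the top exponent $\chi$ of the fiber derivative \cite{Schr}. The inverse maps form a cocycle over $f^{-1}$ that satisfies the same hypothesis. So it suffices to prove $\chi\le\kappa_0$ when $\chi>0$.

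Take a Lyapunov regular point $(x,z_0)$ and put $z_j=A^j(x)z_0$. Let $T_{i,j}:T_{z_i}X\to T_{z_j}X$ be the fiber derivative along its orbit. Let $\Pi_i$ be the Oseledets projection onto the non-positive exponents. For large $n$ and $0\le i\le j\le n$, regularity gives
\begin{gather*}
\|T_{i,j}\Pi_i\|\le e^{\eps n},\qquad \|T_{j,i}(I-\Pi_j)\|\le e^{\eps n},\\
\|T_{i,j}\|\le e^{\chi(j-i)+\eps n},\qquad \|T_{0,n}\|\ge e^{(\chi-\eps)n}.
\end{gather*}
Put $t=e^{-\theta\eta n/4}$. In exponential charts at $z_j$ and $z_{j+1}$, the map $A(f^jp)$ reads $\xi\mapsto T_{j,j+1}\xi+R_j(\xi)$, where $|R_j|\le Ct^2$ and $\|DR_j\|\le Ct$ on the ball $|\xi|\le t$. Since $nte^{\eps n}\to0$, the map
$$(\xi_j)_{0\le j\le n}\mapsto\Big(\sum_{i<j}T_{i+1,j}\Pi_{i+1}R_i(\xi_i)-\sum_{j\le i<n}T_{i+1,j}(I-\Pi_{i+1})R_i(\xi_i)\Big)_{0\le j\le n}$$
is a contraction of the set $\max|\xi_j|\le t$. Its fixed point satisfies $\xi_{j+1}=T_{j,j+1}\xi_j+R_j(\xi_j)$, so it is an orbit of the maps $A(f^jp)$.

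Along this orbit the derivative of $A^n(p)$ is the product of the matrices $T_{j,j+1}+DR_j(\xi_j)$. Expanding the product, it differs from $T_{0,n}$ by at most
$$e^{(\chi+\eps)n}\big((1+Cte^{\eps n})^n-1\big)=o(e^{(\chi-\eps)n}).$$
Hence $\ell(A^n(p))\ge c\,e^{(\chi-\eps)n}$. By \eqref{eq:up}, $\chi-\eps\le\kappa_0+C_1\eta$. Let $\eta\to0$.
\end{proof}

\section{Cohomological equations for equal periodic data}\label{s:two}

In this section $A$ and $B$ are as in Theorem \ref{thm:two}, with
$$K=4(2\tau+1)/\lambda .$$
Proposition \ref{prop:growth} gives $\kappa(A)\le\kappa(B)$. Fix $0<\beta<\theta-K\kappa(B)$, and then $\kappa>\kappa(B)$ with $\beta<\theta-K\kappa$. Thus
$$\ell(A^n(x)),\ \ell(B^n(x))\le Ce^{\kappa n},\qquad 4\kappa\le\theta\lambda .$$

We first solve the equation on the two leaves through $o$. For $x\in W^u$ and $y\in W^s$ put
$$u^+_n(x)=A^n(f^{-n}x)\,B^n(f^{-n}x)^{-1},\qquad u^-_n(y)=A^n(y)^{-1}B^n(y).$$
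For $G=\R$, their limits are the functionals of \cite{KK,LS} for $A-B$ along the paths from $o$ to $x$ and to $y$.

\begin{lemma}\label{lem:leaf}
The limits $u^\pm=\lim u_n^\pm$ exist. On $W^u(R)$ and $W^s(R)$ respectively,
\begin{equation}\label{eq:tail}
d_G(u^\pm,u_n^\pm)\le C\big(Re^{-\lambda n/2}\big)^\theta .
\end{equation}
Moreover $u^+(o)=1$, and $u^+(fx)=A(x)u^+(x)B(x)^{-1}$ for $x\in W^u$.
\end{lemma}

\begin{proof}
We obtain $u^+_{n+1}(x)$ from $u^+_n(x)$ by inserting $A(x')B(x')^{-1}$ in the middle, where $x'=f^{-n-1}x$. Since $A(o)=B(o)$, this element is within $C(Re^{-\lambda n})^\theta$ of $1$. Hence
$$d_G(u^+_{n+1}(x),u^+_n(x))\le CR^\theta e^{(2\kappa-\theta\lambda)n},$$
and summation gives \eqref{eq:tail}. The proof for $u^-$ is the same. The equation follows from $u^+_{n+1}(fx)=A(x)u_n^+(x)B(x)^{-1}$.
\end{proof}

In the hyperbolic case one shows that $u^+=u^-$ at homoclinic points \cite{P2,Sch}. Here the two leaves need not meet outside $o$, so we compare the solutions where the leaves come close.

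\begin{lemma}\label{lem:key}
Let $\delta$ be small, $x\in W^u(\delta^{-2\tau})$ and $y\in W^s(\delta^{-2\tau})$. If $\dist(x,y)\le\delta$, then
$$d_G(u^+(x),u^-(y))\le C\delta^\beta .$$
\end{lemma}

\begin{proof}
Choose integers $n,n'$ between $\frac K2\log\frac1\delta$ and $\frac K2\log\frac1\delta+C$ with $n+n'\in\mathcal N$. By the choice of $K$, $\delta^{-2\tau}e^{-\lambda n/2}\le\delta$, and likewise for $n'$. So $u^+_n(x)$ and $u^-_{n'}(y)$ are within $C\delta^\theta$ of their limits. Also $f^{-n}x$ and $f^{n'}y$ are within $C\delta$ of $o$. Therefore
$$f^{-n}x,\ \dots,\ f^{-1}x,\ y,\ \dots,\ f^{n'-1}y$$
is a periodic $C\delta$-pseudo-orbit. By Lemma \ref{lem:close}, it is within $\delta_1=C\delta(\log\frac1\delta)^a$ of the orbit of a point $p=f^{n+n'}p$.

Put $p'=f^np$. Equality of the periodic data says that $A^{n'}(p')A^n(p)=B^{n'}(p')B^n(p)$, that is,
$$A^n(p)B^n(p)^{-1}=A^{n'}(p')^{-1}B^{n'}(p').$$
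By \eqref{eq:tel}, the left side is within $Cne^{2\kappa n}\delta_1^\theta$ of $u_n^+(x)$. The right side is within $Cn'e^{2\kappa n'}\delta_1^\theta$ of $u^-_{n'}(y)$. Both errors are at most $C\delta^{\theta-K\kappa}(\log\frac1\delta)^{a+1}\le C\delta^\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $x\in M$. For all large $i$, Lemma \ref{lem:dio} provides $x_i\in W^u(2^{\tau i})$ and $y_i\in W^s(2^{\tau i})$ within $2^{-i}$ of $x$. Lemma \ref{lem:key} with $\delta=4\cdot2^{-i}$ shows that $u^+(x_i)$ and $u^+(x_{i+1})$ are both within $C2^{-\beta i}$ of $u^-(y_i)$. So $u^+(x_i)$ and $u^-(y_i)$ converge to a common limit $u(x)$, which does not depend on the choices, and
\begin{equation}\label{eq:approx}
d_G(u(x),u^+(x_i))+d_G(u(x),u^-(y_i))\le C2^{-\beta i}.
\end{equation}

Suppose that $\dist(x,x')\le2^{-i}$, and let $y_i'$ be the point chosen for $x'$. Then $\dist(x_i,y_i')\le3\cdot2^{-i}$, so Lemma \ref{lem:key} and \eqref{eq:approx} give $d_G(u(x),u(x'))\le C2^{-\beta i}$. Thus $u$ is $\beta$-H\"older. Its definition does not involve $\beta$.

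If $x\in W^u$, we may take $x_i=x$ for large $i$, so $u=u^+$ on $W^u$. By Lemma \ref{lem:leaf}, the equation holds on this dense set. By continuity it holds on $M$.
\end{proof}

\section{Cohomological equations for trivial periodic data}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A coboundary has trivial periodic data. Conversely, if the periodic data are trivial, Theorem \ref{thm:two} with $B=1$ gives a normalized solution $u$ that is $\beta$-H\"older for all $\beta<\theta$. Moreover $\kappa(A)=0$.

Consider type (D). By \eqref{eq:tail} and \eqref{eq:approx} there are $n_i=O(i)$ such that $g_i=A^{n_i}(f^{-n_i}x_i)$ satisfies $d_G(g_i,u(x))\le C2^{-\beta i}$. By the first item of Lemma \ref{lem:jets}, the derivatives of $g_i^{\pm1}$ of every finite order up to $r$ are subexponential in $i$. Embed $X$ in a Euclidean space and apply the second item. It shows that $u(x)^{\pm1}$ is bounded in $C^s$, uniformly in $x$, for every $s<r$. Interpolating with the $C^0$ estimate, we find that $u$ is H\"older into $\Diff^s(X)$. This proves I and II.

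We prove III for both types at once. In type (L), let $X=G$, on which $G$ acts by left translations. Let $z=1$ throughout, and let $\Omega\subset X$ be a compact neighborhood of $u(M)^{-1}$. In type (D), let $k=\infty$, let $z$ range over $X$, and let $\Omega=X$.

Take a smooth embedding $\iota$ of $X$ in a Euclidean space. Take a smooth partition of unity $(\omega_j)$ on $M$, and points $p_j\in\operatorname{supp}\omega_j$. Define
$$b(x,w)=\sum_j\omega_j(x)\,\iota\big(u(p_j)^{-1}w\big),\qquad \bar b(w)=\int_Mb(x,u(x)w)\,dx .$$
Both maps are $C^\infty$. If the supports are small, then $\bar b$ is $C^1$-close to $\iota$ on a compact neighborhood of $\Omega$, so it is an embedding near $\Omega$.

\begin{claim}\label{clm:leafwise}
For every $s<k$, the map $(v,z)\mapsto u(\exp(v)x_0)^{-1}z$, where $v$ lies in the unit ball of $\fn^{sc}$, is $C^s$ uniformly in $x_0\in M$.
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:leafwise}]
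Fix a small $\eta>0$. Let $\varphi_n$ be a probability density supported in the ball of radius $e^{-\eta n}$ about $x_0$, with Lipschitz norm at most $Ce^{(\dim M+1)\eta n}$. Write $h=\exp(v)$ and $F(x,z)=(fx,A(x)z)$, and set
$$\Phi_n(v,z)=\int_M\varphi_n(y)\,b\big(F^n(hy,z)\big)\,dy .$$

The functions $\psi_w(x)=b(x,u(x)w)$, for $w\in\Omega$, are uniformly $\beta$-H\"older in $x$ and Lipschitz in $w$. By \eqref{eq:cob},
$$b(F^n(hy,z))=\psi_{u(hy)^{-1}z}(f^n(hy)).$$
Replacing $u(hy)^{-1}z$ by $w=u(hx_0)^{-1}z$ costs $O(e^{-\beta\eta n})$. Now substitute $y'=hy$ and apply Lemma \ref{lem:mix}:
$$\Phi_n(v,z)=\bar b\big(u(hx_0)^{-1}z\big)+O(e^{-\beta\eta n})+O(e^{((\dim M+1)\eta-c)n}).$$
For small $\eta$ the convergence is exponential.

On the other hand, $F$ preserves the foliation whose leaves are the products of an $\exp(\fn^{sc})$-orbit with $X$. Along these leaves its derivative is block triangular. One diagonal block is $L|_{\fn^{sc}}$, whose powers grow at most polynomially. The other is the fiber derivative. The orbits under consideration stay in the compact set $\{(x,u(x)w):x\in M,\ w\in\Omega\}$, and there the fiber derivative of $A^n(x)=u(f^nx)u(x)^{-1}$ is bounded.

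So the first leafwise derivative of $F^n$ is subexponential. By Lemma \ref{lem:jets}, so are the derivatives of $\Phi_n$ of every finite order up to $k$, and $\Phi_n$ converges in $C^s$. Composing with the inverse of $\bar b$ proves the claim.
\end{proof}

The same $u$ solves the equation for the inverse cocycle over $f^{-1}$. So the claim also holds for $\fn^{cu}$, and in particular for $\fn^u$. Journ\'e's theorem \cite{J} says that, for non-integer $s$, a function that is uniformly $C^s$ along two transverse foliations with smooth leaves is $C^s$. Hence $(x,z)\mapsto u(x)^{-1}z$ is $C^s$ for every $s<k$. Inverting, by the inverse function theorem in type (D), gives III.
\end{proof}

\section{Invariant metrics for bounded periodic data}\label{s:bdd}

Now $f\in GL(d,\Z)$ is ergodic, with splitting $\R^d=E^s\oplus E^c\oplus E^u$, and $E^{su}=E^s\oplus E^u$. The hyperbolic case of Theorem \ref{thm:bdd} is in \cite{K,KS1}, so assume $E^c\ne0$. We regard $GL(m,\R)$ as a group of type (B), and lift cocycles to $\R^d$. We write $\delta^{-o(1)}$ for a quantity that is at most $C_\eps\delta^{-\eps}$ for every $\eps>0$.

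Let $A$ be $\theta$-H\"older with $\kappa(A)=0$. Its holonomies are
\begin{align*}
H_v(x)&=\lim A^n(x+v)^{-1}A^n(x)&&(v\in E^s),\\
H_v(x)&=\lim A^n(f^{-n}(x+v))\,A^n(f^{-n}x)^{-1}&&(v\in E^u).
\end{align*}

\begin{lemma}\label{lem:hol}
Put $\alpha=\theta/2$.
\begin{enumerate}
\item The $n$-th term is within $C(|v|e^{-\lambda n/2})^\theta$ of $H_v(x)$. In particular $\|H_v(x)-I\|\le C|v|^\theta$.
\item $H_{v+v'}(x)=H_{v'}(x+v)H_v(x)$ if $v,v'$ lie in the same space, and $A(x+v)H_v(x)=H_{fv}(fx)A(x)$.
\item For every $\eps>0$, the $C^\alpha$ norm of $H_v$ along the cosets of $E^c$ is at most $C_\eps(1+|v|)^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is proved like \eqref{eq:tail}, and the second follows from the definition. The $n$-th term has norm at most $C_\eps e^{\eps n}$. For $h\in E^c$ the vectors $f^jh$ grow polynomially. So by \eqref{eq:tel}, this term changes by at most $C_\eps e^{\eps n}|h|^\theta$ when $x$ is replaced by $x+h$. For $0<|h|\le1$, take $n=\lceil\frac2\lambda\log\frac{2+|v|}{|h|}\rceil$ and use the first item. This gives the H\"older bound, and the choice $|h|=1$ gives the bound on the norm.
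\end{proof}

The next proposition is a non-commutative counterpart of the main step of \cite{LS}.

\begin{proposition}\label{prop:flat}
Suppose that $\xi\in\R^m$ satisfies $H_w(v)H_v(0)\xi=H_v(w)H_w(0)\xi$ for all $v\in E^s$ and $w\in E^u$. Then there are $q\ge1$ and a H\"older map $\sigma:\R^d/q\Z^d\to\R^m$ such that $\sigma(0)=\xi$ and
$$\sigma(x+v)=H_v(x)\sigma(x)\qquad(x\in\R^d,\ v\in E^s\cup E^u).$$
\end{proposition}

\begin{proof}
Let $T_v(x,\xi')=(x+v,H_v(x)\xi')$. Let $U(x)$ be the space of vectors over $x$ on which $T_vT_w=T_wT_v$ for all $v\in E^s$, $w\in E^u$. The field $U$ is $\Z^d$-periodic and $A$-invariant. It is also invariant under holonomy. Indeed, for $v'\in E^s$ we have on $U$
$$T_vT_wT_{v'}=T_{v+v'}T_w=T_wT_vT_{v'},$$
and the case $v'\in E^u$ is symmetric. Thus the $T_v$ extend to an action of $E^{su}$ on $U$, and we write $H_w(x)$ for its linear maps, $w\in E^{su}$.

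The dimension of $U$ is upper semicontinuous and constant along dense leaves, so it is constant. Near $0$, therefore, $U$ is the kernel of finitely many of its defining equations, and these have constant rank. Hence $U$ has an $\alpha$-H\"older frame over a small ball $\Delta\subset E^c$ about $0$.

For $\gamma\in\Z^d$ write $\gamma=\gamma^{su}+\gamma^c$. When $x$ and $x+\gamma^c$ lie in $\Delta$, let $\Psi(\gamma,x)$ be the matrix in this frame of
$$H_{-\gamma^{su}}(x):U(x)\to U(x-\gamma^{su})=U(x+\gamma^c).$$
This is a cocycle over the action of the deck group on the center leaf, and it grows slowly:
\begin{equation}\label{eq:psi}
\Psi(\gamma+\gamma',x)=\Psi(\gamma',x+\gamma^c)\Psi(\gamma,x),\qquad\|\Psi(\gamma,\cdot)^{\pm1}\|_{C^\alpha}\le C_\eps(1+|\gamma|)^\eps .
\end{equation}
By Lemma \ref{lem:dio}, for each fixed $q$, every $y\in\Delta$ is within $\delta$ of some $\gamma^c$ with $\gamma\in q\Z^d$ and $|\gamma|\le C\delta^{-\tau}$.

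\begin{claim}\label{clm:small}
There are $q\ge1$ and $c>0$ such that $\|\Psi(\gamma,x)-I\|\le C|\gamma^c|^c$ for all $x\in\frac14\Delta$ and all $\gamma\in q\Z^d$ with $|\gamma^c|$ small.
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:small}]
Call $\gamma$ \emph{$\delta$-small} if $|\gamma^c|=O(\delta)$ and $|\gamma|=O(\delta^{-\tau})$. Let $\rho$ be the matrix of $A(0)$ on $U(0)$. For $\delta$-small elements, \eqref{eq:psi} and Lemma \ref{lem:hol} give
\begin{equation}\label{eq:hom}
\Psi(\gamma+\gamma',0)\approx\Psi(\gamma',0)\Psi(\gamma,0),\qquad\Psi(f\gamma,0)\approx\rho\,\Psi(\gamma,0)\rho^{-1},
\end{equation}
with errors at most $\delta^{\alpha-o(1)}$. Put $l=m+1$.

\emph{Step 1: almost unipotence.} Let $\mathcal Z$ be the variety of invertible complex matrices $Z$ that commute with $\rho^jZ\rho^{-j}$ for all $j\ge1$. By Hilbert's basis theorem, finitely many $j$ suffice to define it. For $Z\in\mathcal Z$, the matrices $\rho^jZ\rho^{-j}$, $j\in\Z$, commute. They have at most $m$ joint generalized eigenspaces, which $\rho$ permutes, so $\rho^{m!}$ preserves each of them. Hence
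$$Y(Z)=\rho^{m!}Z\rho^{-m!}Z^{-1}$$
is unipotent. By the Nullstellensatz, a power of each entry of $(Y(Z)-I)^l$ is a combination of the finitely many defining equations, with coefficients polynomial in $Z$ and $Z^{-1}$.

Take $Z=\Psi(\gamma,0)$ with $\gamma$ $\delta$-small. By \eqref{eq:hom}, it satisfies those equations up to $\delta^{\alpha-o(1)}$, and $Y(Z)\approx\Psi((f^{m!}-I)\gamma,0)$. Also $\|Z^{\pm1}\|\le\delta^{-o(1)}$. Put $q=|\det(f^{m!}-I)|$, which is nonzero by ergodicity. Every $\delta$-small element of $q\Z^d$ is the image under $f^{m!}-I$ of a $\delta$-small element of $\Z^d$. So there is $c_1>0$ such that
$$\|(\Psi(\gamma,0)-I)^l\|\le C\delta^{c_1}\quad\text{for all $\delta$-small }\gamma\in q\Z^d .$$

\emph{Step 2: slow growth removes the unipotent part.} Let $Z=\Psi(\gamma,0)$ for such a $\gamma$. Put $c_2=\min\{\alpha/4,\,c_1/2l\}$ and $J=\lfloor\delta^{-c_2}\rfloor$. For $j\le J$,
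$$\Psi(j\gamma,0)-Z^j=\sum_{i<j}Z^{j-1-i}\big(\Psi(\gamma,i\gamma^c)-Z\big)\Psi(i\gamma,0).$$
By \eqref{eq:psi}, the number $\mu=\max_{j\le J}\|Z^j\|$ satisfies $\mu\le\delta^{-o(1)}+\mu J(J\delta)^\alpha\delta^{-o(1)}$. Since $J(J\delta)^\alpha\le\delta^{\alpha/2}$, we get $\mu\le\delta^{-o(1)}$. Now
$$Z^j=P(j)+(Z-I)^l\sum_{i=0}^{j-l}\binom{j-1-i}{l-1}Z^i,\qquad P(j)=\sum_{i<l}\binom ji(Z-I)^i .$$
The remainder has norm at most $C\delta^{c_1}J^l\mu=o(1)$. So the polynomial $P$, of degree less than $l$, is bounded by $\delta^{-o(1)}$ at the integers of $[0,J]$. Lagrange interpolation at the nodes $i\lfloor J/l\rfloor$, $0\le i<l$, gives
$$\|Z-I\|=\|P(1)-P(0)\|\le\delta^{-o(1)}/J .$$

\emph{Step 3: other base points.} Given $x\in\frac12\Delta$, choose $\gamma'\in\Z^d$ with $|\gamma'^c-x|\le\delta$ and $|\gamma'|\le C\delta^{-\tau}$. By \eqref{eq:psi},
$$\Psi(\gamma,\gamma'^c)=\Psi(\gamma',\gamma^c)\,Z\,\Psi(\gamma',0)^{-1}.$$
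With Step 2 and the H\"older bound in \eqref{eq:psi}, this gives $\|\Psi(\gamma,x)-I\|\le C\delta^c$, where $c=c_2/2$.

\emph{Step 4: arbitrary $\gamma$.} Let $\gamma\in q\Z^d$ with $|\gamma^c|\le2^{-i_0}$. For $i\ge i_0$ choose $\gamma_i\in q\Z^d$ with $|\gamma_i^c-\gamma^c|\le2^{-i}$ and $|\gamma_i|\le C2^{\tau i}$. We may take $\gamma_{i_0}=0$, and $\gamma_i=\gamma$ for all large $i$. Each $\gamma_{i+1}-\gamma_i$ is $2^{-i}$-small. So $\Psi(\gamma,x)$ is a product of factors $I+O(2^{-ci})$ with $i\ge i_0$, and it equals $I+O(2^{-ci_0})$. This proves the claim.
\end{proof}

For $\gamma\in q\Z^d$ with $\gamma^c$ in a small ball $\Delta'\subset E^c$ about $0$, put $\sigma(\gamma^c)=\Psi(\gamma,0)\xi$. By \eqref{eq:psi} and the claim, $\sigma$ is well defined and H\"older on a dense subset of $\Delta'$. It extends to a H\"older section of $U$ over $\Delta'$ with $\sigma(x+\gamma^c)=\Psi(\gamma,x)\sigma(x)$ for $\gamma\in q\Z^d$. This relation is exactly what makes the formula
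$$\sigma(x+w+\gamma)=H_w(x)\sigma(x)\qquad(x\in\Delta',\ w\in E^{su},\ \gamma\in q\Z^d)$$
consistent. By Lemma \ref{lem:dio}, every point of $\R^d$ has this form with $w$ bounded. By Lemma \ref{lem:hol}, $\sigma$ is uniformly H\"older along $E^s$, $E^u$ and $E^c$, hence H\"older.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
Let $K_0$ bound $\ell$ on the periodic data. Proposition \ref{prop:growth} gives $\kappa(A)=0$. We first find an inner product at $0$ that is preserved by $A(0)$ and by the holonomy of every $su$-cycle at $0$.

Let $\delta$ tend to $0$ along a fixed non-principal ultrafilter on $\{2^{-i}\}$. A \emph{chain} from $x$ to $y$ in $\T^d$ is a family, indexed by $\delta$, of concatenations of boundedly many orbit segments. We require total length $O(\log\frac1\delta)$ and all jumps $O(\delta)$, including those from $x$ and to $y$. The endpoints may depend on $\delta$. The \emph{value} of a chain is the product of $A$ along it, and has distortion $\delta^{-o(1)}$. By Lemma \ref{lem:dio}, any two points are joined by a chain.

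Take a chain from $0$ to $0$, and add boundedly many copies of the fixed point so that its length lies in $\mathcal N$. By Lemma \ref{lem:close} and \eqref{eq:tel}, the new value is within $\delta^{\theta-o(1)}$ of a periodic datum. The powers of $A(0)$ are periodic data as well, so the original value has distortion at most $K_0^2+o(1)$. The limits of such values thus form a semigroup with compact closure $S$ in $GL(m,\R)$. A compact subsemigroup of a topological group is a group. So $S$ preserves an inner product $g_0$, and $A(0)\in S$.

Consider an $su$-cycle at $0$. For each of its corners $x$ fix a chain from $0$ to $x$, with value $P_x$; at the two ends take the empty chain. We show that $P_y^{-1}HP_x$ converges to an element of $S$ for each leg, from $x$ to $y$ with holonomy $H$. Take $n=\lceil C\log\frac1\delta\rceil$, so large that the $n$-th term in the definition of $H$ has error $O(\delta)$ and the relevant iterates of $x$ and $y$ are $\delta$-close.

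For a stable leg, let $Q$ be the value of a chain from $f^nx$ to $0$. Then
$$P_y^{-1}HP_x=\big(QA^n(y)P_y\big)^{-1}\big(QA^n(x)P_x\big)+o(1).$$
For an unstable leg, let $P'$, $Q_x$, $Q_y$ be the values of chains from $0$ to $f^{-n}x$, from $x$ to $0$, and from $y$ to $0$. Then
$$P_y^{-1}HP_x=(Q_yP_y)^{-1}\big(Q_yA^n(f^{-n}y)P'\big)\big(Q_xA^n(f^{-n}x)P'\big)^{-1}(Q_xP_x)+o(1).$$
Every bracket is the value of a chain from $0$ to $0$. Multiplying over the legs shows that the holonomy of the cycle lies in $S$.

Now apply Proposition \ref{prop:flat} to the cocycle induced by $A$ on quadratic forms, with $\xi=g_0$. We obtain a H\"older, holonomy invariant field $\sigma$ of quadratic forms on $\R^d/q\Z^d$. It is positive definite near $0$, hence everywhere, because every leaf is dense. The push-forward of $\sigma$ by $A$ is also continuous and holonomy invariant, and equals $g_0$ at $0$. So it agrees with $\sigma$ on a dense leaf, and therefore everywhere.

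Finally, $f$ permutes $\Z^d/q\Z^d$. Hence $\sum_{\gamma\in\Z^d/q\Z^d}\sigma(\cdot+\gamma)$ is an $A$-invariant H\"older field of inner products on $\T^d$.
\end{proof}

\end{document}
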